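\documentclass[12pt,a4paper,leqno]{article}
\usepackage{amssymb,amsthm}
\usepackage[centertags]{amsmath}

\numberwithin{equation}{subsection}
\swapnumbers
\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{question}[equation]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ex}{\mathbb E\,}
\newcommand{\Prob}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\bH}{\mathbf H}
\newcommand{\One}{\mathbf 1}
\newcommand{\D}{\mathrm d}
\newcommand{\E}{\mathrm e}
\newcommand{\I}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\renewcommand{\phi}{\varphi}
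\newcommand{\Capa}{\operatorname{Cap}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Law}{\operatorname{Law}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sif}{$\sigma$\nobreakdash-field}

\begin{document}

\title{The Fourier Transform of the Brownian Web}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Brownian web is a black noise, and so has no expansion into Wiener
chaos. A substitute is constructed: a unitary map from all square
integrable functionals of the web onto $L_2$ of an explicit measure on
compact planar sets, under which conditioning on an open set becomes
multiplication by an indicator. The compact sets are pieces of the
range of a L\'evy process. It follows that the spectrum is simple, and
that the web can be reassembled after a cut along a closed set if and
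only if the set has zero parabolic capacity. Three questions of
Tsirelson are answered.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

A function of random signs has a Fourier-Walsh expansion, and a
function of white noise has an It\^o expansion. Each expansion is a
unitary map onto $L_2$ of a measure on finite sets. Conditioning on a
region amounts to discarding the sets not contained in it. For a black
noise \cite{TV}, finite sets are of no use.

Tsirelson \cite[Sect.~7.3]{Ts04} proved that coalescing Brownian
motions, the Brownian web, generate a black noise over the time axis.
Warren and Watanabe \cite{WW} showed that its spectral sets have
Hausdorff dimension at most $1/2$. The spectral measure itself was
computed for the position of a single particle \cite{Ts99,WW}. Ellis
and Feldheim \cite{EF} showed that the web factorizes over rectangles.
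It is thus a black noise over the plane, as are the scaling limit of
percolation \cite{SS} and the directed landscape \cite{GGH}. We
strengthen these results on the web by finding its entire spectral
resolution.

\emph{Transform.} Let $Z$ be the planar L\'evy process whose L\'evy
measure is $(\partial_xp_t(x))^2\,\D t\,\D x$, where $p$ is the heat
kernel. Let $m$ be the distribution of a piece of its closed range,
with starting point and duration chosen according to Lebesgue measure,
plus a unit atom at the empty set. The main result, Theorem
\ref{main}, gives a unitary map $U$ from $L_2$ of the web \emph{onto}
$L_2(m)$ such that
\[
 U\,\Ex(F\mid\F_D)(M)=\One_{\{M\subset D\}}\,UF(M)
\]
for every square integrable $F$ and every open $D\subset\R^2$. Here
$\F_D$ describes the web inside $D$.

\emph{Spectral sets.} For every random variable, almost all nonempty
spectral sets on the time axis have dimension exactly $1/2$, and their
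distribution is absolutely continuous with respect to that of a piece
of the Brownian zero set. This answers the last two questions of
\cite[Sect.~7.4]{Ts04}. On the space axis the dimension is $1$. See
Sect.~\ref{s:sets}.

\emph{Regions.} The web outside a closed set determines the whole web
if and only if the set has zero capacity for the kernel $1/(|t|+x^2)$.
The Borel sets that, together with their complements, split the web
into two independent factors are also characterized. See
Sect.~\ref{s:regions}.

\emph{Sensitivity.} All nonconstant random variables have the same
threshold of sensitivity, and none of them satisfies the influence
condition $\bH(F)=0$ of \cite[Sect.~6.4]{Ts04}. This answers the last
question of that section in the negative. See Sect.~\ref{s:sens}.

The transform is defined for functions of one particle in
Sect.~\ref{s:one}. The essential point, proved in Sect.~\ref{s:whole},
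is that these functions and their products over consecutive time
intervals exhaust the web. Blackness and the theorem of \cite{EF} are
not assumed; both follow. We work on the line. The consequences for
the time axis are transferred to the circle, the setting of
\cite{Ts04}, in \ref{timespec}.

Throughout, Hilbert spaces are real, `span' means closed linear span,
and \sif s are taken $\bmod\,0$.

\section{A First Look}

\subsection{Coalescing walks}

Let a walk be driven by a planar array of random signs: at each step
it uses the sign at its current space-time position. Take a function
$f$ of its final position. A Fourier-Walsh coefficient vanishes unless
its set of points has at most one point at each instant. For such a
set $z_1,\dots,z_n$, ordered by time, the coefficient has the form
\[
 p(z_1-z_0)\cdot\prod_{j=1}^{n-1}q(z_{j+1}-z_j)\cdot f'(z_n)\,.
\]
Here $z_0$ is the starting point, $p$ is the transition probability,
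$q$ is its discrete gradient, and $f'$ is the gradient of the
conditional mean of $f$. This is the calculation of
\cite[Prop.~1.1]{Ts99}, made there for linear $f$.

The middle product has no scaling limit. However, it depends neither
on $z_0$ nor on $f$. So its square may be moved into the reference
measure, leaving a function of the first and the last point only. We
carry out this idea directly in continuous time; the discrete model
will not be used again.

Expansions of another kind, into stochastic integrals along
trajectories of the flow, were given by Dorogovtsev \cite{Do} and
Riabov \cite{Ri}.

\subsection{The web and its sub-\protect\sif s}

Points of $\R^2$ are written $z=(t,x)$; time is horizontal. For $t>0$
put
\[
 p(t,x)=p_t(x)=\frac{\E^{-x^2/2t}}{\sqrt{2\pi t}}\,,\qquad
 q(t,x)=-\partial_xp_t(x)=\frac xt\,p_t(x)\,,
\]
and let $p=q=0$ for $t\le0$. The heat semigroup is denoted by $P_t$.

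The Brownian web \cite{TW,FINR} assigns a path $(X^z_t)_{t\ge s}$ to
each $z=(s,x)$. Any finitely many of these paths are standard Brownian
motions, independent until they meet and equal afterwards. For an open
set $D$, let $\F_D$ be generated by the random variables
\begin{equation}\label{gen}
 g(X^z_r)\,\One\{(v,X^z_v)\in D\text{ for all }v\in[s,r]\}\,,
\end{equation}
where $z=(s,x)$, $r>s$, and $g$ is bounded and Lipschitz. We write
$\F=\F_{\R^2}$, $H=L_2(\F)$, $\F_{s,t}=\F_{(s,t)\times\R}$ and
$H_{s,t}=L_2(\F_{s,t})$.

\begin{lemma}\label{indep}
If open sets $D_1,\dots,D_n$ are disjoint, then
$\F_{D_1},\dots,\F_{D_n}$ are independent and generate
$\F_{D_1\cup\dots\cup D_n}$.
\end{lemma}

\begin{proof}
The second claim holds since the graph of a path is connected. For
the first, start finitely many numbered particles in each $D_i$ and
give them independent Brownian motions. Call a particle alive until it
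leaves its $D_i$. Move each cluster of coalesced particles by the
increments belonging to its first alive member, or to its first member
if none is alive. Different clusters use different Brownian motions,
so we get coalescing Brownian motions. Alive particles from different
$D_i$ never meet. Hence the paths from $D_i$, stopped on leaving it,
depend only on their own Brownian motions.
\end{proof}

We use freely the following standard facts, which reflect the quick
coalescence of paths from nearby points. Let $R=(s,t)\times I$ be an
open rectangle, possibly unbounded. The path from $(s,x)$, $x\in I$,
observed until it leaves $R$, is $\F_R$-measurable and has a version
jointly measurable in $x$. For a fixed $r$ after the starting time,
$X^z$ continues after $r$ as the path from $(r,X^z_r)$, almost surely.
Consequently
\begin{equation}\label{split}
 L_2(\F_R)=L_2(\F_{(s,r)\times I})\otimes L_2(\F_{(r,t)\times I})
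 \quad\text{for }s<r<t\,,
\end{equation}
the tensor product of two random variables being their usual product.

\section{The Spectral Space}

\subsection{A L\'evy process}

Let $Z_\ell=(T_\ell,S_\ell)$, $\ell\ge0$, be the L\'evy process in
$\R^2$ with L\'evy measure $q(t,x)^2\,\D t\,\D x$ and with no drift or
Gaussian part. That is,
\begin{gather*}
 \Ex\E^{-\la T_\ell+\I kS_\ell}=\E^{-\ell\Psi(\la,k)}\,,\\
 \Psi(\la,k)=\iint(1-\E^{-\la t}\cos kx)\,q(t,x)^2\,\D t\,\D x
\end{gather*}
for $\re\la\ge0$. Since $p_t^2=(4\pi t)^{-1/2}p_{t/2}$, we have
\[
 \int\cos(kx)\,q(t,x)^2\,\D x=
 \frac1{\sqrt{4\pi t}}\Big(\frac1{2t}-\frac{k^2}4\Big)\E^{-k^2t/4}\,.
\]
Integration in $t$ gives, for $\la>0$ and $a=\la+k^2/4$,
\begin{equation}\label{Psi}
 \Psi(\la,k)=\frac{\sqrt a}2+\frac{k^2}{8\sqrt a}
 =\frac{\la+k^2/2}{2\sqrt a}\,.
\end{equation}
Thus $T$ is a stable subordinator of index $1/2$, and $S$ is a
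symmetric Cauchy process. Let $u=\int_0^\infty\Law(Z_\ell)\,\D\ell$ be
the potential measure. It is locally finite, and its Laplace-Fourier
transform is $1/\Psi$.

The process is linked to the web by the following identity.

\begin{lemma}\label{pair}
For $x,y\in\R$, the measure
$\Prob(X^{(0,x)}_t=X^{(0,y)}_t\in\D w)\,\D t$ is the convolution of $u$
with the measure $p_t(w-x)p_t(w-y)\,\D t\,\D w$.
\end{lemma}

\begin{proof}
Until the two paths meet, their half-sum and their difference are
independent Brownian motions, of variances $t/2$ and $2t$. Afterwards
the common path is a standard Brownian motion. So the first measure
has the transform
\[
 \frac{\E^{\I k(x+y)/2}\,\E^{-|x-y|\sqrt a}}{\la+k^2/2}\,.
\]
The function $p_t(w-x)p_t(w-y)=p_{2t}(x-y)\,p_{t/2}(w-\frac{x+y}2)$ has
the transform with the same numerator and with denominator $2\sqrt a$.
By \eqref{Psi} the ratio is $1/\Psi$.
\end{proof}

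\subsection{A measure on compact sets}

Let $\cC$ be the space of compact subsets of $\R^2$ with the Hausdorff
metric, the empty set being an isolated point. Denote by $M_\ell$ the
closure of $Z([0,\ell])$.

\begin{definition}
The measure $m$ on $\cC$ is
\[
 m=\delta_\emptyset+\int_{\R^2}\D z\int_0^\infty\D\ell\;\Law(z+M_\ell)\,.
\]
\end{definition}

The process $T$ increases strictly and jumps whenever $S$ does.
Therefore $m$-almost every $M$ is the graph of a continuous function
on a compact set of times. If $M\ne\emptyset$, we denote its first and
last points by $\al(M)$ and $\be(M)$. Under $m$,
\begin{equation}\label{ends}
 \al\text{ and }\be-\al\text{ have the joint distribution }
 \D z\otimes u\,.
\end{equation}
In particular, $m$ is $\sigma$-finite.

The closed range of $T$ is distributed as the zero set of a Brownian
motion. It has Lebesgue measure zero, so almost every $M$ misses a
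given vertical line.

\begin{lemma}\label{disjoint}
For $m\otimes m$-almost every pair of sets, their projections to the
time axis are disjoint.
\end{lemma}

\begin{proof}
The projections lie in the zero sets of two independent Brownian
motions, started from $0$ at different instants. At the later instant
the pair of motions is not at the origin, and planar Brownian motion
does not hit points.
\end{proof}

Let $\hat H_{s,t}$ be the subspace of $L_2(m)$ of functions vanishing
unless $M\subset(s,t)\times\R$. If $M_1$ lies before $M_2$, put
$q(M_1,M_2)=q(\al(M_2)-\be(M_1))$; if either set is empty, put
$q(M_1,M_2)=1$. For $\psi_1\in\hat H_{r,s}$ and $\psi_2\in\hat H_{s,t}$
define
\begin{equation}\label{circ}
 (\psi_1\circ\psi_2)(M)=\frac{\psi_1(M_1)\,\psi_2(M_2)}{q(M_1,M_2)}\,,
\end{equation}
where $M_1,M_2$ are the parts of $M$ before and after the instant $s$.
The denominator is nonzero almost everywhere, and its sign matters.

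\begin{lemma}\label{tensor}
The product $\circ$ is associative and identifies
$\hat H_{r,s}\otimes\hat H_{s,t}$ with $\hat H_{r,t}$, for
$-\infty\le r<s<t\le\infty$.
\end{lemma}

\begin{proof}
If both parts are nonempty, exactly one jump of $Z$ crosses the
instant $s$. Apply the compensation formula to this jump. The path
before it, the jump, and the path after it become independent, the two
durations are integrated over $(0,\infty)$ separately, and the jump has
the distribution $q^2\,\D z$. Taking $\al(M_2)$ as the variable instead
of the jump, we find that $(M_1,M_2)$ has the distribution
\[
 q(M_1,M_2)^2\,m(\D M_1)\,m(\D M_2)\,.
\]
This is also true when a part is empty, and unitarity follows. For
three parts, either order of multiplication divides by the product of
$q$ over consecutive nonempty parts.
\end{proof}

Continuous tensor products were built from random sets, in particular
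from Brownian zeros, in \cite{Ts00}, following an idea of Warren; see
also \cite{Li}.

\subsection{Capacity}

For a probability measure $\nu$ on $\R^2$ put
\[
 I(\nu)=\iint\frac{\nu(\D s\,\D x)\,\nu(\D t\,\D y)}{|t-s|+(x-y)^2}\,.
\]
The \emph{parabolic capacity} $\Capa(A)$ is the supremum of $1/I(\nu)$
over all $\nu$ with compact support in $A$. We compare it with
\[
 c(A)=\int_{\R^2}\Prob\big((z+M_\zeta)\cap A\ne\emptyset\big)\,\D z\,,
\]
where $\zeta$ is an independent exponential variable of mean $1$. Note
that $c(A)=0$ if and only if $m$-almost every $M$ misses $A$. The
argument below is the classical one for L\'evy processes; see
\cite{Ha} and \cite[Ch.~II]{Be}.

\begin{lemma}\label{cap}
For open or compact subsets $A$ of a fixed bounded set, $c(A)$ is
finite and comparable to $\Capa(A)$.
\end{lemma}

\begin{proof}
Let $\chi(\omega,k)=\Psi(-\I\omega,k)$ and
$\varrho=|\omega|^{1/2}+|k|$. The function $\chi$ is continuous,
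satisfies $\chi(r^2\omega,rk)=r\chi(\omega,k)$, and has positive real
part off the origin. Hence $\re(1+\chi)^{-1}\asymp(1+\varrho)^{-1}$.
Put
\[
 J(\nu)=(2\pi)^{-2}\iint|\hat\nu|^2\re(1+\chi)^{-1}\,\D\omega\,\D k\,.
\]
By homogeneity,
\[
 \frac1{|t|+x^2}\asymp\int_0^\infty\E^{-t^2/r^4-x^2/r^2}\,\frac{\D r}{r^3}\,.
\]
Parseval's identity for each of these Gaussians gives
$I(\nu)\asymp\iint|\hat\nu|^2\varrho^{-1}$. Now $\varrho^{-1}$ is
locally integrable, $|\hat\nu|\le1$, and $|\hat\nu|\ge1/2$ on a fixed
neighborhood of $0$. So $I(\nu)\asymp J(\nu)$ for probability measures
on our bounded set. For a smooth $h$ of compact support,
$J(h)=\int h(w)\,\Ex h(w+Z_\zeta)\,\D w$.

Let $G$ be open and bounded, and let $\sigma$ be the entrance time of
$z+Z$ into $G$. The measure
\[
 \nu_G=\int\Prob(\sigma<\zeta,\ z+Z_\sigma\in\cdot\,)\,\D z
\]
lives on $\overline G$ and has mass $c(G)$. By the strong Markov
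property, $\nu_G*\Law(Z_\zeta)$ does not exceed Lebesgue measure. It
follows that $c(G)<\infty$, and that $J(h)\le c(G)$ for every
mollification $h$ of $\nu_G$. By Fatou's lemma,
$J(\nu_G/c(G))\le1/c(G)$. Let $G$ shrink to a compact set $K$ with
$c(K)>0$. A weak limit point $\nu$ of these normalized measures lives
on $K$ and satisfies $J(\nu)\le1/c(K)$.

Conversely, let $\nu$ be a probability measure on $K$, and let $h$ be a
mollification of $\nu$ supported in a neighborhood $G$ of $K$. For
$Y_z=\int_0^\zeta h(z+Z_\ell)\,\D\ell$ we have
\[
 \int\Ex Y_z\,\D z=1\,,\qquad\int\Ex Y_z^2\,\D z=2J(h)\le2J(\nu)\,.
\]
By the Cauchy-Schwarz inequality, $c(G)\ge1/(2J(\nu))$. Since $M_\zeta$
is compact, $c(G)$ decreases to $c(K)$ as $G$ shrinks to $K$.

This proves the lemma for compact sets. For open sets, both $c$ and
$\Capa$ are suprema over compact subsets.
\end{proof}

\begin{lemma}\label{cover}
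Suppose that, as $r\to0$, a compact set $K$ can be covered by
$O(r^{-2})$ rectangles of duration $r^2$ and height $r$. Then
$\Capa(K)=0$. In particular, $m$-almost every $M$ misses a given
horizontal line.
\end{lemma}

\begin{proof}
For a probability measure $\nu$ on $K$, the Cauchy-Schwarz inequality
gives $(\nu\otimes\nu)\{|t-s|+(x-y)^2\le v\}\ge\mathrm{const}\cdot v$
for small $v$. Integrating against $v^{-2}\,\D v$ we get
$I(\nu)=\infty$. The last claim follows by \ref{cap}.
\end{proof}

\section{One Particle}\label{s:one}

\subsection{One time interval}

Let $s<t$, and let $f$ be a bounded Borel function. Put
$f'_t(r,y)=\partial_yP_{t-r}f(y)$ for $r<t$, and $f'_t=0$ for $r\ge t$.
We assign to the random variable $f(X^{(s,x)}_t)$ the function
\begin{equation}\label{formula}
 M\mapsto\begin{cases}
 P_{t-s}f(x)&\text{if }M=\emptyset,\\
 p\big(\al(M)-(s,x)\big)\,f'_t\big(\be(M)\big)&\text{otherwise.}
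 \end{cases}
\end{equation}
It vanishes unless $M\subset(s,t)\times\R$. Let
$V_{s,t}\subset H_{s,t}$ be the span of these random variables, over
all $x$ and $f$.

\begin{lemma}\label{iso}
The assignment \eqref{formula} extends to a linear isometry
$U_{s,t}:V_{s,t}\to\hat H_{s,t}$.
\end{lemma}

\begin{proof}
Let $s=0$. The empty set accounts for the product of expectations. By
It\^o's formula,
\[
 f(X^{(0,x)}_t)=P_tf(x)+\int_0^tf'_t(r,X^{(0,x)}_r)\,\D X^{(0,x)}_r\,.
\]
The bracket of two paths grows at rate $1$ after coalescence and at
rate $0$ before it. So the covariance of $f(X^{(0,x)}_t)$ and
$g(X^{(0,y)}_t)$ is the integral of $f'_tg'_t$ against the first
measure of \ref{pair}. It is therefore equal to
\[
 \iint p(z-(0,x))\,p(z-(0,y))\,(f'_tg'_t)(z+w)\,\D z\,u(\D w)\,.
\]
By \eqref{ends} this is the contribution of nonempty sets to the
scalar product. The case $x=y$, $f=g$ shows that the integrals
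converge absolutely.
\end{proof}

\begin{lemma}\label{tail}
Let $|f|\le1$, $t-s=\eps\le\ga^2$, and
$\psi=U_{s,t}f(X^{(s,x)}_t)$. Let $\cA$ consist of the nonempty $M$
whose first point has space coordinate outside $[x-\ga,x+\ga]$. Then
\[
 \int_\cA\psi^2\,\D m\le2\E^{-\ga^2/2\eps}\,.
\]
\end{lemma}

\begin{proof}
Let $s=x=0$ and $h(z)=\int f'_t(z+w)^2\,u(\D w)$. We have to bound the
integral of $p_r(y)^2h(r,y)$ over $0<r<\eps$, $|y|>\ga$. For every
$x'$,
\[
 \iint p_r(y-x')^2\,h(r,y)\,\D r\,\D y=\Var f(X^{(0,x')}_t)\le1\,.
\]
Averaging over $x'$ with the weight $p_\eps(x')$ replaces the kernel by
$(4\pi r)^{-1/2}p_{\eps+r/2}(y)$. On our domain the ratio of $p_r(y)^2$
to this kernel is at most
\[
 \sqrt{3\eps/r}\;\E^{-y^2/r+y^2/2\eps}\le\sqrt{3\eps/r}\;\E^{-\ga^2/2r}
 \le\sqrt3\,\E^{-\ga^2/2\eps}\,,
\]
since $r^{-1/2}\E^{-\ga^2/2r}$ increases for $r\le\ga^2$.
\end{proof}

\subsection{Many time intervals}

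\begin{lemma}\label{consistent}
For $r<s<t$ we have $V_{r,t}\subset V_{r,s}\otimes V_{s,t}$, and
$U_{r,s}\otimes U_{s,t}$ agrees with $U_{r,t}$ on $V_{r,t}$ under the
identification of \ref{tensor}.
\end{lemma}

\begin{proof}
Let $F=f(X^{(r,x)}_t)$ and $\xi=X^{(r,x)}_s$. Treated as a random
vector in $H_{s,t}$, it is $\Phi(\xi)$, where
$\Phi(y)=f(X^{(s,y)}_t)\in V_{s,t}$. Its coordinates in an orthonormal
basis of $V_{s,t}$ are bounded Borel functions of $\xi$. The inclusion
follows.

Apply $U_{s,t}$ to the second factor. At a set $M_2$ we get $g(\xi)$,
where
\[
 g(y)=\begin{cases}
 P_{t-s}f(y)&\text{if }M_2=\emptyset,\\
 p\big(\al(M_2)-(s,y)\big)\,f'_t(\be(M_2))&\text{otherwise.}
 \end{cases}
\]
Now fix $M_2$ and apply $U_{r,s}$. If $M_2=\emptyset$, then
$g'_s=f'_t$ before the instant $s$. Otherwise, before that instant,
\[
 g'_s(w)=q(\al(M_2)-w)\,f'_t(\be(M_2))\,.
\]
Thus, when $M_1$ and $M_2$ are both nonempty, the result is
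\[
 p\big(\al(M_1)-(r,x)\big)\,q(M_1,M_2)\,f'_t(\be(M_2))\,.
\]
Dividing by $q(M_1,M_2)$ we get $U_{r,t}F(M_1\cup M_2)$. When a part is
empty, the same conclusion follows from the semigroup property of
$P_t$.
\end{proof}

(The spaces $V_{s,t}$ form an inclusion system in the sense of
\cite{BM}, and the next step is the usual passage from such a system to
a continuous tensor product.)

For $\pi=\{t_0<\dots<t_n\}$ let
$V_\pi=V_{t_0,t_1}\otimes\dots\otimes V_{t_{n-1},t_n}$. These spaces
increase with $\pi$. The corresponding isometries are consistent, by
\ref{consistent} and the equality $U_{s,t}1=\One_{\{\emptyset\}}$. Let
$W_{s,t}$ be the span of all $V_\pi$ with $\pi\subset[s,t]$, and
$W=W_{-\infty,\infty}$. We have obtained an isometry $U:W\to L_2(m)$
such that $UF(\emptyset)=\Ex F$ and
\begin{equation}\label{rule}
\begin{gathered}
 W_{r,t}=W_{r,s}\otimes W_{s,t}\,,\\
 U(FG)=UF\circ UG\quad\text{for }F\in W_{r,s},\ G\in W_{s,t}\,.
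\end{gathered}
\end{equation}
The first paragraph of the last proof shows also, by induction, that
for bounded Borel $f_j$,
\begin{equation}\label{cyl}
 f_1(X^{(t_0,x)}_{t_1})\cdots f_n(X^{(t_0,x)}_{t_n})\in V_\pi\,.
\end{equation}

\begin{lemma}\label{onto}
$U$ maps $W_{s,t}$ onto $\hat H_{s,t}$.
\end{lemma}

\begin{proof}
It is enough to treat finite $s,t$. Let $z=(r,x)$ and $z'=(r',x')$ be
points of the strip $(s,t)\times\R$. If $r<r'$, the centered indicator
of the event $X^z_{r'}>x'$ has the transform
\[
 p(\al(M)-z)\,p(z'-\be(M))\qquad(M\ne\emptyset)\,,
\]
of norm at most $1/2$. If $r\ge r'$, this function vanishes. Take
smooth functions $\phi_1,\phi_2$ of compact support in the strip, and
integrate against
\[
 (\partial_r-\tfrac12\partial_x^2)\phi_1(z)\cdot
 (-\partial_{r'}-\tfrac12\partial_{x'}^2)\phi_2(z')\,\D z\,\D z'\,.
\]
We find that $\phi_1(\al)\phi_2(\be)\in UW_{s,t}$. By \eqref{ends},
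$UW_{s,t}$ contains every element of $\hat H_{s,t}$ that depends only
on the first and the last point.

Divide $(s,t)$ into $2^n$ equal intervals. Let $\mathcal G_n$ be the
\sif\ that records which of the corresponding pieces of $M$ are empty,
and the first and last points of the others. The denominators in
\eqref{circ} are $\mathcal G_n$-measurable. So, by \eqref{rule},
$UW_{s,t}$ contains every $\mathcal G_n$-measurable element of
$\hat H_{s,t}$. The \sif s $\mathcal G_n$ increase, and $m$ is
$\sigma$-finite on each. They generate the Borel \sif\ $\bmod\,0$,
because the recorded finite sets converge to $M$ in the Hausdorff
metric.
\end{proof}

For $F\in W$ put $\mu_F=(UF)^2\,m$. Regard $F$ as a random vector
$F^{s,t}$ in $W_{s,t}$, determined by the web outside the strip
$(s,t)\times\R$. By \eqref{rule}, for any Borel set $\cA\subset\cC$,
\begin{equation}\label{cond}
 \mu_F\{M:M\cap((s,t)\times\R)\in\cA\}=\Ex\mu_{F^{s,t}}(\cA)\,.
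\end{equation}

\subsection{Locality}

A \emph{box} is a rectangle $R=(s,t)\times I$ with $I=(a-\eta,a+\eta)$.
A \emph{box variable} of $R$ is the indicator of an event
\[
 X^{(s,a)}\text{ stays in $I$ during $[s,t]$, and }X^{(s,a)}_t\in J\,,
\]
where $J$ is an interval. It is $\F_R$-measurable.

\begin{lemma}\label{local}
A box variable $B$ of $R$ belongs to $W_{s,t}$, and $UB(M)=0$ for
almost all $M\not\subset\overline R$.
\end{lemma}

\begin{proof}
Divide $[s,t]$ by points $t_j$ into $n$ intervals of length $\eps$,
with $n$ a power of $2$. Let
\[
 B_n=\One_J(X^{(s,a)}_t)\prod_j\One_{\overline I}(X^{(s,a)}_{t_j})\,.
\]
Then $B_n\to B$ in $L_2$, so $B\in W_{s,t}$ by \eqref{cyl}.

Fix $\ga>0$. Let $\cA_n$ consist of the sets $M$ such that, in some
strip $(t_{j-1},t_j)\times\R$, the first point of $M$ exists and is
farther than $\ga$ from $\R\times I$. Given the web outside this strip,
$B_n$ is either $0$ or of the form $f(X^{(t_{j-1},y)}_{t_j})$ with
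$y\in\overline I$ and $|f|\le1$. By \eqref{cond} and \ref{tail},
\[
 \mu_{B_n}(\cA_n)\le2n\,\E^{-\ga^2/2\eps}\to0\,,
\]
and so $\mu_B(\cA_n)\to0$. Almost every $M\subset(s,t)\times\R$ having
a point farther than $\ga$ from $\R\times I$ belongs to $\cA_n$ for all
large $n$, since $M$ is the graph of a continuous function. By Fatou's
lemma such sets are $\mu_B$-negligible.
\end{proof}

\section{The Whole Web}\label{s:whole}

\subsection{Keeping particles apart}

\begin{lemma}\label{boxes}
For every open $D$, the space $L_2(\F_D)$ is spanned by finite products
of box variables whose boxes are disjoint, have closures in $D$, and
have time intervals that pairwise either coincide or are disjoint.
\end{lemma}

\begin{proof}
Products of the variables \eqref{gen} span $L_2(\F_D)$. The indicator
in \eqref{gen} is an increasing limit of Lipschitz functions of the
distance from the graph to $\R^2\setminus D$. Hence it suffices to
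approximate
\[
 F=\phi\big(X^{z_1}|_{[s_1,r_1]},\dots,X^{z_k}|_{[s_k,r_k]}\big)\,,
\]
where $\phi$ is bounded, is uniformly continuous for the uniform norm,
and vanishes unless all $k$ graphs are at distance at least $\ga>0$
from $\R^2\setminus D$. Number the paths so that $r_1\ge\dots\ge r_k$.

Choose $0<\rho<\eta<\ga/2$ and a time grid of mesh less than $\ga/2$
containing all $s_i,r_i$. `Rounding' will mean rounding down to
$\rho\Z$. We simulate the paths on the grid. Particle $i$ appears at
time $s_i$ at its rounded starting position, as a \emph{leader}, and
disappears at time $r_i$. At each instant $t_j$ of the grid we do two
things.
\begin{itemize}
\item As long as some two leaders are at distance at most $2\eta$, we
take the first such pair. The one with the larger number stops being a
leader, and from now on copies the position of the other. (The other
lives at least as long.)
\item Each remaining leader, at position $a$ say, follows $X^{(t_j,a)}$
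until $t_{j+1}$, and its position is then rounded. If this path leaves
$(a-\eta,a+\eta)$, the simulation is aborted.
\end{itemize}
Let $Y^i$ be the linear interpolation of the positions of particle $i$.
Put $\tilde F=\phi(Y^1,\dots,Y^k)$, or $\tilde F=0$ if the simulation
was aborted.

There are finitely many possible histories without abortion. The
indicator of each is a product of box variables, one for each step of
each leader. Boxes of the same step are disjoint. If $\phi\ne0$ on the
history, their closures lie in $D$. So $\tilde F$ is a linear
combination of products of the required kind.

Consider the following event: for every $i$ and every step in
$[s_i,r_i]$, the path $X^{z_i}$ and the path started from its rounded
position at the beginning of the step both move by less than $\eta$,
and coincide at the end of the step. If $\eps_j$ are the lengths of the
steps, this event fails with probability at most
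\[
 \mathrm{const}\cdot k\sum_j\big(\E^{-\eta^2/2\eps_j}+\rho/\sqrt{\eps_j}\,\big)\,.
\]
For fixed $\eta$ this is made arbitrarily small by choosing first the
grid and then $\rho$. On the event there is no abortion, and each
leader is at the rounded position of its true path. Also, one particle
starts copying another only when their true paths are within $3\eta$.

The distance between two true paths is a nonnegative martingale. After
first being at most $3\eta$, it exceeds $\sqrt\eta$ with probability at
most $3\sqrt\eta$. So, outside a further event of probability
$3k^2\sqrt\eta$, every $Y^i$ is uniformly within $k\sqrt\eta+2\eta$ of
$X^{z_i}$. Letting $\eta\to0$ we get $\tilde F\to F$ in $L_2$.
\end{proof}

\subsection{One particle at a time is enough}

Box variables of the same time interval involve several particles at
once. We now separate them in time.

For a box $R=(s,t)\times I$, let $K(R)$ be the space of all
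$F\in W_{s,t}\cap L_2(\F_R)$ such that $UF$ vanishes for
$M\not\subset\overline R$. It contains the constants and, by
\ref{local}, the box variables of $R$. Let $K_0(R)$ be its subspace of
mean zero.

If $R$ is cut by vertical lines into boxes $R^1,\dots,R^n$, then
\begin{equation}\label{Ksplit}
 K(R)=K(R^1)\otimes\dots\otimes K(R^n)\,.
\end{equation}
Indeed, $K(R)$ is the intersection of three subspaces, each of which
factorizes, by \eqref{split}, \eqref{rule}, \ref{tensor} and
\ref{onto}. And for closed subspaces,
$(A_1\otimes A_2)\cap(B_1\otimes B_2)=(A_1\cap B_1)\otimes(A_2\cap B_2)$.

\begin{definition}
A \emph{chain} in an open set $D$ is a product $G_1\cdots G_n$
($n\ge0$) with $G_j\in K_0(R_j)$, where the boxes $R_j$ have closures
in $D$ and pairwise disjoint time intervals.
\end{definition}

A chain belongs to $W$. By \eqref{rule}, its transform vanishes unless
$M$ is contained in $\bigcup\overline R_j$ and meets every
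$\overline R_j$.

\begin{lemma}\label{chains}
Chains in $D$ span $L_2(\F_D)$.
\end{lemma}

\begin{proof}
By \ref{boxes} it suffices to approximate $B_1\cdots B_k$, where the
$B_i$ are box variables of disjoint boxes $R_i$ with a common time
interval. Approximations on different time intervals can then be
multiplied, by independence.

Divide the interval into $n$ equal parts. By \eqref{Ksplit} we have
orthogonal decompositions
\[
 B_i=\sum_{A\subset\{1,\dots,n\}}B_{i,A}\,,\qquad
 B_{i,A}\in\bigotimes_{j\in A}K_0(R_i^j)\,.
\]
By \eqref{rule}, $\|B_{i,A}\|^2$ is the $\mu_{B_i}$-measure of the sets
that meet exactly the strips numbered by $A$. The \sif s $\F_{R_i}$ are
independent. Hence the products $B_{1,A_1}\cdots B_{k,A_k}$ are
orthogonal, and the norm of each is the product of the norms.

If $A_1,\dots,A_k$ are pairwise disjoint, the product lies in the span
of chains. The sum of all other products has the squared norm
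\[
 (\mu_{B_1}\otimes\dots\otimes\mu_{B_k})
 \{\text{two of the $k$ sets meet the same strip}\}\,.
\]
The measures $\mu_{B_i}$ are finite and absolutely continuous with
respect to $m$. By \ref{disjoint} the time projections of the $k$ sets
are almost surely disjoint, and they are compact. So the squared norm
tends to $0$ as $n\to\infty$.
\end{proof}

Taking $D=\R^2$ we get $W=H$. Thus $U$ is a unitary map of $H$ onto
$L_2(m)$, and $W_{s,t}=H_{s,t}$ by \eqref{rule}. For an open or closed
set $A$, let $\Pi_A$ be the projection in $H$ that corresponds to
multiplication by $\One_{\{M\subset A\}}$. The lemma gives
\begin{equation}\label{half}
 L_2(\F_D)\subset\Ran\Pi_D\quad\text{for every open }D\,.
\end{equation}

\subsection{Horizontal cuts}

For the opposite inclusion we need the next lemma, which is due to
Ellis and Feldheim \cite{EF}. Their idea is to replace the web near
the cut by independent noise. We keep this idea, and use the transform
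in place of their estimates of excursions.

\begin{lemma}\label{lines}
If $\Gamma=\R\times\{a,b\}$, then $\F_{\R^2\setminus\Gamma}=\F$.
\end{lemma}

\begin{proof}
It suffices to approximate $F=f(X^{(s,x)}_t)$, $|f|\le1$, by elements
of $L_2(\F_{\R^2\setminus\Gamma})$. Let $N_\eta$ be the closed
$\eta$-neighborhood of $\{a,b\}$. Divide $[s,t]$ into $n$ steps of
length $\eps\le\eta^2$, and introduce random Markov operators
\[
 Q_jg(y)=g(X^{(t_{j-1},y)}_{t_j})\,,\qquad
 \tilde Q_jg(y)=\begin{cases}
 Q_jg(y)&\text{if }y\notin N_\eta,\\
 P_\eps g(y)&\text{if }y\in N_\eta.
 \end{cases}
\]
Then $F=Q_1\cdots Q_nf(x)$. Put $G=\tilde Q_1\cdots\tilde Q_nf(x)$.
The operators of different steps are independent and have mean
$P_\eps$. So Jensen's inequality gives $\|G\|\le\|F\|$.

Modify $\tilde Q_j$ by killing the path from $y\notin N_\eta$ if it
moves by $\eta$ during the step. The modified $G$ is
$\F_{\R^2\setminus\Gamma}$-measurable. It differs from $G$ by at most
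the killed mass, which is at most $1$ and has expectation at most
$4n\E^{-\eta^2/2\eps}$. So the distance from $G$ to
$L_2(\F_{\R^2\setminus\Gamma})$ tends to $0$ as $n\to\infty$.

Next,
\[
 F-G=\sum_j\tilde Q_1\cdots\tilde Q_{j-1}(Q_j-\tilde Q_j)Q_{j+1}\cdots Q_nf(x)\,.
\]
Given the web outside the $j$-th strip, the $j$-th term is
\[
 \int_{N_\eta}\big(Q_jg(y)-P_\eps g(y)\big)\,\nu(\D y)
\]
for some probability measure $\nu$ and some $g$ with $|g|\le1$. Its
transform vanishes at $\emptyset$. Let
$\Pi=\Pi_{\R\times(\R\setminus N_{2\eta})}$. By \eqref{cond},
\ref{tail} and Minkowski's inequality,
\[
 \|\Pi(F-G)\|\le n\sqrt2\,\E^{-\eta^2/4\eps}\to0\,.
\]
Finally, since $\|G\|\le\|F\|\le1$,
\[
 \|F-G\|^2\le2\langle F-G,F\rangle\le2\|\Pi(F-G)\|+4\|F-\Pi F\|\,.
\]
The last term does not depend on $n$. It tends to $0$ with $\eta$,
because almost every $M$ is a compact set missing $\Gamma$, by
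\ref{cover}.
\end{proof}

\subsection{The transform}

\begin{theorem}\label{main}
There is exactly one unitary operator $U:L_2(\F)\to L_2(\cC,m)$ such
that

(a) for $s<t$, $x\in\R$ and bounded Borel $f$, the function
$Uf(X^{(s,x)}_t)$ is given by \eqref{formula};

(b) $U(FG)=UF\circ UG$ whenever $F\in H_{-\infty,s}$ and
$G\in H_{s,\infty}$.

\noindent
Moreover, for every open $D\subset\R^2$ and every $F\in L_2(\F)$,
\begin{equation}\label{diag}
 U\,\Ex(F\mid\F_D)=\One_{\{M\subset D\}}\cdot UF\,.
\end{equation}
\end{theorem}

\begin{proof}
The operator has been constructed, and it is unique since $W=H$. In
view of \eqref{half}, it remains to show that
$\Ran\Pi_D\subset L_2(\F_D)$.

First let $D=\R\times(a,b)$ and $D'=\R\times(\R\setminus[a,b])$. By
\ref{lines} and \ref{chains}, chains in $D\cup D'$ span $H$. Each box
of such a chain lies in $D$ or in $D'$. If all its boxes lie in $D$,
the chain belongs to $L_2(\F_D)$ and is fixed by $\Pi_D$. Otherwise it
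is annihilated by $\Pi_D$. The inclusion follows.

For a rectangle $R=(s,t)\times(a,b)$ we now have, by \eqref{split},
\[
 \Ran\Pi_R=L_2(\F_{\R\times(a,b)})\cap H_{s,t}=L_2(\F_R)\,.
\]
If $E$ is a finite union of rectangles with disjoint time intervals,
then $\Ran\Pi_E\subset L_2(\F_E)$ by (b) and \ref{tensor}.

Let $D$ be arbitrary. Almost every $M$ is the graph of a continuous
function on a compact set of irrational instants. If such an $M$ lies
in $D$, then it lies in some $E\subset D$ of the above form with
rational vertices. There are countably many such $E$, so the spaces
$\Ran\Pi_E$ span $\Ran\Pi_D$.
\end{proof}

\begin{corollary}
The conditional expectations $\Ex(\,\cdot\mid\F_D)$, for open $D$,
commute and generate a maximal commutative algebra of operators on $H$.
In other words, the spectrum of the web over the plane is simple.
\end{corollary}

\begin{proof}
The sets $\{M:M\subset D\}$ generate the Borel \sif\ of $\cC$, so the
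algebra is that of multiplications by $L_\infty(m)$.
\end{proof}

\section{Consequences}

\subsection{Spectral sets}\label{s:sets}

By \eqref{diag},
\[
 \mu_F\{M:M\subset D\}=\|\Ex(F\mid\F_D)\|^2\,.
\]
So $\mu_F=(UF)^2m$ is the spectral measure of $F$ over the plane. Its
image $\bar\mu_F$ under projection to the time axis is the spectral
measure in the sense of \cite[Sect.~3.4]{Ts04}.

\begin{example}\label{position}
Let $X=X^{(0,0)}_1$. Truncating $f(x)=x$ and passing to the limit in
\eqref{formula}, we get $UX(M)=p(\al(M))$ for nonempty
$M\subset(0,1)\times\R$, and $UX(M)=0$ otherwise. Thus $\mu_X$ is
equivalent to the restriction of $m$ to these sets. For every
$\F_{0,1}$-measurable $F\in H$ of mean zero,
\[
 \mu_F=\Big(\frac{UF}{p\circ\al}\Big)^2\mu_X\,.
\]
It is known \cite[Sect.~7.4]{Ts04}, \cite{WW} that $\bar\mu_X$ is the
distribution of $(\theta-\mathcal Z)\cap[0,1]$, where $\mathcal Z$ is
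the Brownian zero set and $\theta$ is independent and uniform on
$(0,1)$.
\end{example}

\begin{corollary}\label{timespec}
Let $F$ be a square integrable functional of the web on the line or on
the circle. Then $\bar\mu_F$ is absolutely continuous with respect to
the projection of $m$. In particular, $\bar\mu_F$-almost every nonempty
set is perfect and has Hausdorff dimension $1/2$. If $F$ is
$\F_{0,1}$-measurable and $\Ex F=0$, then $\bar\mu_F\ll\bar\mu_X$.
\end{corollary}

\begin{proof}
On the line this follows from Theorem \ref{main}, Example
\ref{position} and the properties of Brownian zeros.

On the circle, \ref{indep}, \eqref{split} and \ref{boxes} hold with the
same proofs, boxes being of small height. The web inside such a box is
a copy of the web inside a box on the line. By independence of the
boxes, a product as in \ref{boxes} has the same norms of conditional
expectations given unions of vertical strips as a corresponding product
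on the line. So its spectral measure is absolutely continuous with
respect to the projection of $m$. The random variables with this
property form a closed linear subspace, since a spectral measure of a
set is the squared norm of an orthogonal projection
\cite[Sect.~3.4]{Ts04}. Hence all random variables have it. The other
claims follow as before.
\end{proof}

There are thus no nonempty finite spectral sets, which is the theorem
that the noise of coalescence is black.

\begin{corollary}
The \sif s $\F_{\R\times(a,b)}$, with spatial shifts, form a black
noise whose nonempty spectral sets have Hausdorff dimension $1$. It is
not isomorphic to the noise $(\F_{s,t})$.
\end{corollary}

\begin{proof}
The factorization property, proved in \cite{EF}, follows also from
\eqref{diag}, \ref{cover} and \ref{indep}. The spectral sets are
projections of the sets $M$ to the space axis, that is, pieces of the
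closed range of the Cauchy process $S$. These have dimension $1$
\cite{BG}. An isomorphism of noises preserves spectral measures.
\end{proof}

For comparison, the spectral set of a crossing event in critical
percolation has dimension $3/4$ \cite{GPS}.

\subsection{Where the web can be cut}\label{s:regions}

The problem of finding the regions over which a planar noise factorizes
is raised in \cite[Sect.~8.1]{Ts04}. For the web, rectangles were
treated in \cite{EF}. On the other hand, a planar black noise always
fails to factorize across the graph of some continuous function
\cite{Ts13}. Here is the exact condition.

\begin{theorem}\label{cuts}
For a closed set $\Gamma\subset\R^2$,
\[
 \F_{\R^2\setminus\Gamma}=\F\quad\text{if and only if}\quad\Capa(\Gamma)=0\,.
\]
In particular, an open set $D$ satisfies
$\F_D\otimes\F_{\R^2\setminus\overline D}=\F$ if and only if
$\Capa(\partial D)=0$.
\end{theorem}

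\begin{proof}
By \eqref{diag}, the equality holds if and only if almost every $M$
misses $\Gamma$. Apply \ref{cap} to the compact subsets of $\Gamma$.
For the second claim use \ref{indep}.
\end{proof}

\begin{example}
A curve of finite length satisfies the condition of \ref{cover}. So
does the graph $x=f(t)$, over a bounded interval, of a function that is
H\"older continuous with exponent $1/2$. The web can therefore be cut
along any closed set covered by countably many such curves.

No smaller exponent will do. Let $f$ be a fractional Brownian motion of
index $h<1/2$ on $[0,1]$, and let $\nu$ be Lebesgue measure lifted to
its graph. The density of $f(t)-f(s)$ is at most $|t-s|^{-h}$, whence
\[
 \Ex I(\nu)\le\pi\int_0^1\!\!\int_0^1|t-s|^{-h-1/2}\,\D s\,\D t<\infty\,.
\]
Fix a typical sample path and extend it by constants. It is H\"older
continuous with every exponent below $h$, yet the web above its graph
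and the web below it do not determine the whole web.
\end{example}

One may also assign the boundary to one of the two sides, or consider
sets that are not open. For a compact $C$, let $\F_C$ be the
intersection of the $\F_D$ over open $D\supset C$. By \eqref{diag},
$L_2(\F_C)=\Ran\Pi_C$. For a Borel set $A$, let $\F_A$ be generated by
the $\F_C$ with compact $C\subset A$. For open sets this agrees with
the old definition, by \eqref{diag} again. A factorization extends to
all Borel sets only if it is classical \cite[Sect.~6.3]{Ts04}. We can
now tell exactly which sets survive for the web.

Call $A$ \emph{quasi-clopen} if, for every bounded open $O$ and every
$\eps>0$, there is a compact set $C$ such that $\One_A|_C$ is
continuous and $\Capa(O\setminus C)<\eps$.

\begin{theorem}
For every Borel set $A$ the \sif s $\F_A$ and $\F_{\R^2\setminus A}$
are independent. They generate $\F$ if and only if $A$ is quasi-clopen.
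\end{theorem}

\begin{proof}
Compact sets $C'\subset A$ and $C''\subset\R^2\setminus A$ have disjoint
neighborhoods. Apply \ref{indep} and shrink the neighborhoods; we get
\[
 L_2(\F_{C'\cup C''})=L_2(\F_{C'})\otimes L_2(\F_{C''})\,.
\]
Independence follows. The sets $C'\cup C''$ are precisely the compact
sets on which $\One_A$ is continuous, and they are closed under finite
unions. So the two \sif s generate $\F$ if and only if there is an
increasing sequence $C_n$ of such sets with almost every $M$ contained
in some $C_n$.

Given such a sequence, $c(O\setminus C_n)\to0$ by dominated
convergence, since $c(O)<\infty$. By \ref{cap}, $A$ is quasi-clopen.

Conversely, let $A$ be quasi-clopen and let $O_n$ be open disks
increasing to $\R^2$. By \ref{cap} we may choose the $C_n$ increasing,
with $c(O_n\setminus C_n)<2^{-n}$. By the Borel-Cantelli lemma, almost
every $M$ misses $O_n\setminus C_n$ for all large $n$. It is then
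contained in $C_n$ for large $n$.
\end{proof}

\subsection{Sensitivity and influences}\label{s:sens}

Everything here concerns the time axis and, by \ref{timespec}, holds on
the circle as well as on the line. Let $N_\eps(M)$ be the number of
intervals $[j\eps,(j+1)\eps)$ met by the time projection of $M$.

\begin{lemma}\label{count}
For $m$-almost every nonempty $M$,
\[
 0<\liminf_{\eps\to0}\sqrt\eps\,N_\eps(M)\le
 \limsup_{\eps\to0}\sqrt\eps\,N_\eps(M)<\infty\,.
\]
\end{lemma}

\begin{proof}
Let $n(\eps)$ be the number of jumps of $T$ on $[0,\ell]$ that exceed
$\eps$. By the law of large numbers for the Poisson process,
$\sqrt\eps\,n(\eps)\to\ell/(2\sqrt\pi)$. Clearly $N_\eps\ge n(\eps)$.
After removing these jumps we are left with $n(\eps)+1$ time intervals,
of total length at most $\int_0^\eps n(v)\,\D v=O(\sqrt\eps)$. They meet
$O(1/\sqrt\eps)$ intervals of the grid.
\end{proof}

\begin{corollary}
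Resample the web on each interval $[j\eps,(j+1)\eps)$ independently,
with probability $\theta=\theta(\eps)$. Let $F\in H$ be nonconstant,
and let $F'$ be its value on the new web. Then, as $\eps\to0$,
\begin{align*}
 \Cov(F,F')\to0\quad&\text{if and only if}\quad\theta/\sqrt\eps\to\infty\,,\\
 \Cov(F,F')\to\Var F\quad&\text{if and only if}\quad\theta/\sqrt\eps\to0\,.
\end{align*}
\end{corollary}

\begin{proof}
The covariance equals $\int_{M\ne\emptyset}(1-\theta)^{N_\eps}\,\D\bar\mu_F$.
Use \ref{count}, dominated convergence and Fatou's lemma along
subsequences.
\end{proof}

In \cite[Sect.~6.4]{Ts04} the sum of squared influences is defined by
\[
 \bH(F)=\limsup\sum_j\Big(\Ex\sqrt{\Var\big(F\bigm|
 \F_{-\infty,t_{j-1}}\vee\F_{t_j,\infty}\big)}\Big)^2\,,
\]
the upper limit being taken along finite partitions of the time axis,
ordered by refinement. It is shown there that a noise is black if
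$\bH$ vanishes identically, and that $\bH(g\circ F)\le\bH(F)$ for
$1$-Lipschitz $g$. The variables with $\bH(F)=0$ generate the
\emph{jetblack} \sif, and it is asked whether this \sif\ is nontrivial
for every black noise.

\begin{theorem}
For the noise of coalescence, $\bH(F)>0$ for every nonconstant
$F\in H$. So this noise is black, but its jetblack \sif\ is trivial.
\end{theorem}

\begin{proof}
After truncation and scaling we may assume that $|F|\le1$ and $F$ is
still nonconstant. The conditional variances are then at most $1$.
Hence the expectation of the square root is at least the expectation of
the conditional variance itself, which is the $\bar\mu_F$-measure of
the sets meeting $(t_{j-1},t_j)$.

Choose an integer $b$ such that the set $\cA$ of nonempty compact
subsets of $(-b,b)$ has positive $\bar\mu_F$-measure. Given any
partition with $k$ points, refine it by adding $\eps\Z\cap[-b,b]$, where
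$1/\eps$ is an integer. At most $2b/\eps+k$ of the resulting intervals
lie in $[-b,b]$. By the Cauchy-Schwarz inequality, the sum for the
refined partition is at least
\[
 \frac1{2b+k\eps}\Big(\int_\cA\sqrt\eps\,N_\eps\,\D\bar\mu_F\Big)^2\,.
\]
By \ref{count} and Fatou's lemma, the lower limit of this expression as
$\eps\to0$ is bounded below by a positive number independent of the
given partition.
\end{proof}

Our construction used two special features of the web: spectral sets
are graphs over time, and a single particle is enough to generate them.
Percolation offers no evident counterpart of either.

\begin{question}
Is the spectrum of the planar noise of percolation simple? What about
the directed landscape?
\end{question}

\end{document}
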